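\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Curvature Equations without Boundary Conditions]
{Curvature Equations without Boundary Conditions and Higher Order Cheeger Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the constants $c$ for which the $k$-curvature equation $H_k=c$ has an admissible solution on a given bounded convex domain, and we show that at the critical constant a solution is convex and unique, although no boundary condition is imposed. The critical constant is a Cheeger constant defined by quermassintegrals. We prove that its minimizer is unique and that it satisfies a Brunn--Minkowski inequality.
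\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded convex domain, $n\geq2$, and put $K=\ol\Omega$. No regularity of $\p\Omega$ is assumed. Fix $1\leq k\leq n$. For $g\in C^2(\Omega)$ let $\kappa[g]$ be the principal curvatures of the graph of $g$, oriented so that they are nonnegative when $g$ is convex. Write $H_k[g]=\sigma_k(\kappa[g])$, where $\sigma_k$ is the $k$-th elementary symmetric polynomial. We study the equation
\begin{equation}\label{eq-main}
H_k[g]=c\quad\text{in }\Omega
\end{equation}
for a constant $c>0$, with no condition on $\p\Omega$. The equation is elliptic at $g$ if $H_j[g]>0$ for $1\leq j\leq k$, and such functions are called \emph{admissible}. For $k<n$ they need not be convex.

A convex body is a compact convex set with nonempty interior, and $B$ is the closed unit ball. For a compact convex set $C$, define $P_j(C)$ by the Steiner formula
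\[
|C+tB|=\sum_{j=0}^nP_j(C)\,t^j .
\]
Thus $P_k$ is $\binom nk$ times the $k$-th quermassintegral, and $P_k(C)=\frac1k\int_{\p C}\sigma_{k-1}$ when $\p C$ is smooth. We define
\begin{equation}\label{eq-cheeger}
\Lambda_k(K)=\inf\Big\{\frac{P_k(C)}{|C|}:\ C\subset K\text{ is a convex body}\Big\},
\end{equation}
and we call a minimizer a \emph{$k$-Cheeger set} of $K$.

When $k=1$, \eqref{eq-main} is the constant mean curvature equation and $\Lambda_1$ is the usual Cheeger constant. Finn \cite{Finn} showed that the only solution of $H_1=2$ on the unit disc is the hemisphere. Giusti \cite{Giusti} found the solvability condition on general domains. He proved that in the extremal case the solution is unique up to a constant and is vertical along the boundary. Uniqueness of the Cheeger set of a convex body is due to Caselles, Chambolle and Novaga \cite{CCN} for smooth uniformly convex bodies, and to Alter and Caselles \cite{AC} in general. When $k=n$, the minimizer in \eqref{eq-cheeger} is $K$ itself, and the analogue of Giusti's theory was developed by Urbas \cite{Urbas84}.

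For $1<k<n$, Trudinger \cite{Trudinger} obtained the necessary condition $c|E|\leq\frac1k\int_{\p E}\sigma_{k-1}$ for all $(k-1)$-convex subdomains $E$. He treated the Dirichlet problem when this condition holds with a uniform margin and $\p\Omega$ satisfies a curvature inequality. Huang, Qu, Wang and Wo \cite{HQWW} constructed convex solutions whose Gauss image is a prescribed strictly convex subdomain of the hemisphere. To our knowledge, the critical value of $c$, the behavior of admissible solutions at that value, and the uniqueness of minimizers in \eqref{eq-cheeger} have all remained open in this range. The proofs for $k=1$ use the lattice properties of sets of finite perimeter, which have no known substitute for $k\geq 2$. Moreover, there is no purely interior curvature estimate when $k\geq3$ \cite{Urbas90}.

We settle these questions for all convex domains and all $k$.

\begin{theorem}\label{thm-set}
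Every convex body $K$ has exactly one $k$-Cheeger set $L$. There is a function $f\in C^\infty(\inte L)$ such that
\[
D^2f>0,\qquad H_k[f]=\Lambda_k(K),\qquad |Df(x)|\to\infty\ \text{ as }x\to\p L .
\]
\end{theorem}

Our main result shows that $\Lambda_k(K)$ is the exact threshold for \eqref{eq-main}, and that $f$ is the only admissible function that reaches it.

\begin{theorem}\label{thm-main}
Let $\Omega$ be a bounded convex domain, and let $L$ and $f$ be given by Theorem~\ref{thm-set} for $K=\ol\Omega$.
\begin{enumerate}
\item If $0<c<\Lambda_k(K)$, then \eqref{eq-main} has a solution $g\in C^\infty(\ol\Omega)$ with $D^2g>0$.
\item If $g\in C^2(\inte L)$ is admissible and $H_k[g]\geq\Lambda_k(K)$, then $g-f$ is constant.
\end{enumerate}
Consequently, \eqref{eq-main} has an admissible $C^2$ solution if and only if either $c<\Lambda_k(K)$, or $c=\Lambda_k(K)$ and $L=K$. In the second case the solution is unique up to a constant.
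\end{theorem}

In particular, on a convex domain it is enough to test Trudinger's condition on convex subsets. We also obtain a convexity theorem for the capillary problem with zero contact angle. Results of this type for mean curvature go back to Korevaar \cite{Korevaar}.

\begin{corollary}\label{cor-cap}
Let $g\in C^2(\Omega)$ be an admissible solution of \eqref{eq-main}. Suppose that, for some $x_0\in\Omega$, we have $Dg(x)\cdot(x-x_0)\to+\infty$ as $x\to\p\Omega$. Then $c=\Lambda_k(K)$, $L=K$, and $g-f$ is constant. In particular $D^2g>0$.
\end{corollary}

The ratio $|K|/P_1(K)$ is not superadditive under Minkowski addition when $n\geq3$ \cite{FGM}. On the other hand $1/\Lambda_1$ is superadditive, as one sees by letting $p\to1$ in the inequality of \cite{CCS} for the $p$-Laplace eigenvalue. We prove the corresponding inequality for every $k$.

\begin{theorem}\label{thm-BM}
Let $K_0,K_1$ be convex bodies with $k$-Cheeger sets $L_0,L_1$. Then
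\[
\Lambda_k(K_0+K_1)^{-1/k}\geq\Lambda_k(K_0)^{-1/k}+\Lambda_k(K_1)^{-1/k}.
\]
Equality holds if and only if $L_0$ and $L_1$ are homothetic and $L_0+L_1$ is the $k$-Cheeger set of $K_0+K_1$.
\end{theorem}

The proofs take place on the side of the Legendre transform. There \eqref{eq-main} becomes the torus invariant case of the complex Monge--Amp\`ere type equation $\chi^n=\psi\,\chi^{n-k}\wedge\omega^k$, and the numbers $P_k$ play the role of intersection numbers. This reduction is familiar from the work of Collins and Sz\'ekelyhidi \cite{CS} on toric manifolds. Its advantage is that ellipticity of the transformed equation is the same as convexity. Non-convex solutions are then reached by comparison.

The paper is arranged as follows. Section~\ref{sec-pre} collects facts about the transformed operator. Section~\ref{sec-C2} contains a curvature estimate that is localized in the normal variable. In Section~\ref{sec-exist} we construct $L$ and $f$ from a family of normalized Dirichlet problems. In Section~\ref{sec-unique} we prove the uniqueness of $L$ and a convergence lemma. Theorem~\ref{thm-main} and Corollary~\ref{cor-cap} are proved in Section~\ref{sec-rigid}, and Theorem~\ref{thm-BM} in Section~\ref{sec-BM}.

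\section{Preliminaries}\label{sec-pre}

We write $h_C$ for the support function of $C$, and $B_R$ for the open ball of radius $R$ about the origin. A function is called \emph{strongly convex} if it is smooth and its Hessian is positive definite. Set
\[
v(p)=\sqrt{1+|p|^2}.
\]
The principal curvatures $\kappa[g]$ are the eigenvalues of $D^2v(Dg)\,D^2g$. We use the standard monotonicity of $\sigma_k$ in the following form: if $g$ is admissible, and if $D\tilde g=Dg$ and $D^2\tilde g\geq D^2g$ at a point, then $H_k[\tilde g]\geq H_k[g]$ at that point.

For a positive definite matrix $A$ and a strongly convex function $u$, put
\[
G_p(A)=\sigma_k\big(A^{-1}D^2v(p)\big),\qquad G[u](p)=G_p(D^2u(p)).
\]
Then $G[v]=\binom nk$. If $f=u^*$ is the Legendre transform of $u$, then
\begin{equation}\label{eq-legendre}
H_k[f](Du(p))=G[u](p).
\end{equation}

\begin{lemma}\label{lem-convex}
The function $G_p$ is homogeneous of degree $-k$ and strictly convex, and its gradient is negative definite. Moreover
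\begin{equation}\label{eq-super}
G_p(A+A')^{-1/k}\geq G_p(A)^{-1/k}+G_p(A')^{-1/k},
\end{equation}
with equality only if $G_p(A)^{1/k}A=G_p(A')^{1/k}A'$.
\end{lemma}

\begin{proof}
After a linear change of variables, $D^2v(p)=I$ and $A^{-1}$ is diagonal with entries $\kappa_i$. For a symmetric matrix $X$, let $Y=A^{-1/2}XA^{-1/2}$. For an index set $J$ with $|J|=k$, let $\kappa_J=\prod_{i\in J}\kappa_i$, and denote principal submatrices by the subscript $J$. Then
\[
G_p(A+sX)=\sum_{|J|=k}\kappa_J\det\big(I-sY+s^2Y^2\big)_J+O(s^3).
\]
The first derivative at $s=0$ is $-\sum_J\kappa_J\tr Y_J$. The second derivative is
\[
\sum_J\kappa_J\Big(2\tr (Y^2)_J+(\tr Y_J)^2-\tr (Y_J)^2\Big)\geq\sum_J\kappa_J\tr(Y^2)_J ,
\]
which is positive if $X\neq0$. Here $\tr(Y_J)^2$ is the trace of the square of $Y_J$. For \eqref{eq-super}, let $r=G_p(A)^{-1/k}$ and $r'=G_p(A')^{-1/k}$. Then $(A+A')/(r+r')$ is a convex combination of $A/r$ and $A'/r'$, and $G_p=1$ at both of these matrices.
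\end{proof}

Let $u,w\in C^2(\ol{B_R})$ be strongly convex. If $G[w]\leq G[u]$ in $B_R$ and $w\leq u$ on $\p B_R$, then $w\leq u$. Indeed, $w+\epsilon v-u$ has no interior maximum for $\epsilon>0$, because $G_p$ is strictly decreasing. We refer to this as the comparison principle.

For a smooth convex function $u$, define nonnegative measures $M_j(u)$ by
\[
\det(D^2u+tD^2v)\,dp=\sum_{j=0}^nt^jM_j(u).
\]
If $u$ is strongly convex, then $M_k(u)=G[u]\,M_0(u)$. Each $M_j(u)$ is a fixed linear combination of the Monge--Amp\`ere measures of $u+tv$, $t=0,\dots,n$. These measures are weakly continuous under locally uniform convergence \cite{RT}. Hence $M_j$ extends to all finite convex functions, and it is weakly continuous in the same sense.

For a convex Lipschitz function $u$ on $\R^n$, let $Z(u)$ be the compact convex set with support function $\lim_{t\to\infty}u(tp)/t$. We have
\[
\inte Z(u)\subset\p u(\R^n)\subset Z(u),\qquad Z(u+w)=Z(u)+Z(w),\qquad Z(v)=B,
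\]
and mollification does not change $Z(u)$. The Monge--Amp\`ere measure of $u+tv$ therefore has total mass $|Z(u)+tB|$. Comparing coefficients gives
\begin{equation}\label{eq-mass}
M_j(u)(\R^n)=P_j(Z(u)),\qquad 0\leq j\leq n .
\end{equation}

\begin{lemma}\label{lem-flux}
Let $f$ be a finite convex function on $\R^n$ that is strongly convex in the interior of a convex body $C$. Then $\int_{\inte C}H_k[f]\,dx\leq P_k(C)$.
\end{lemma}

\begin{proof}
Let $w(p)=\max_{x\in C}(x\cdot p-f(x))$, so that $Z(w)=C$. On the open set $Df(\inte C)$, the function $w$ is the Legendre transform of $f$. By \eqref{eq-legendre} and a change of variables, the $M_k(w)$-measure of this set is $\int_{\inte C}H_k[f]\,dx$. Now apply \eqref{eq-mass}.
\end{proof}

We shall use the following existence theorem.

\begin{theorem}\label{thm-dirichlet}
Let $\varphi\in C^\infty(\p B_R)$, and let $\psi\in C^\infty(\ol{B_R})$ be positive. There is a unique strongly convex $u\in C^\infty(\ol{B_R})$ with $G[u]=\psi$ in $B_R$ and $u=\varphi$ on $\p B_R$.
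\end{theorem}

\begin{proof}
This is a special case of \cite[Theorem 1.1]{GS}; the values $k=1,n-1,n$ are covered by \cite{GL10,GL12,GL13}. That theorem concerns a compact Hermitian manifold $(M,\omega)$ with smooth boundary, and the equation $\chi_u^n=\tilde\psi\,\chi_u^{n-k}\wedge\omega^k$, where $\chi_u=\chi+\frac{\sqrt{-1}}2\p\bar\p u>0$ and $\tilde\psi>0$. It states that the Dirichlet problem with smooth data has a unique smooth solution, provided there is a subsolution with the same boundary values.

We take $M=\ol{B_R}\times\sqrt{-1}\,(\R^n/\mathbb Z^n)$, $\omega=\frac{\sqrt{-1}}2\p\bar\p v$, $\chi=0$ and $\tilde\psi=\binom nk/\psi$. Extend $\varphi$ smoothly to $\ol{B_R}$. Then $\varphi+T(v-\sqrt{1+R^2})$ is a subsolution for large $T$. By uniqueness the solution is invariant under the torus, and for invariant functions the equation reads $G[u]=\psi$.
\end{proof}

\section{The second order estimate}\label{sec-C2}

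In this section we bound the curvature of a convex solution on the part of its graph that is visible from a point below it. The estimates of Sheng, Urbas and Wang \cite{SUW} are localized instead by a hyperplane section. That localization is not available to us, since such sections may meet the boundaries of our approximate solutions.

We need a concavity inequality of the type introduced by Guan, Ren and Wang \cite{GRW}, with a gain in the constant as in Zhang \cite{Zhang}. For positive curvatures it has a short proof. We write $\sigma_{j;p}$ and $\sigma_{j;pq}$ for $\sigma_j$ with the indicated variables omitted, and $F^p=\sigma_{k-1;p}$.

\begin{lemma}\label{lem-concave}
Let $k\geq2$. There is $\epsilon=\epsilon(n,k)>0$ with the following property. Suppose that $\kappa_1\geq\dots\geq\kappa_n>0$, that $\kappa_k\leq\epsilon\kappa_1$, and that $\sum_pF^p\xi_p=0$. Then
\[
-\sum_{p\neq q}\sigma_{k-2;pq}\,\xi_p\xi_q+\frac1{\kappa_1}\sum_{p>1}F^p\xi_p^2\geq\Big(1+\frac1k\Big)\frac{F^1\xi_1^2}{\kappa_1}.
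\]
\end{lemma}

\begin{proof}
Let $a=\sigma_{k-1;1}=F^1$, $b=\sigma_{k;1}$ and $y=b/a$, so that $\sigma_k=a(\kappa_1+y)$. Dots denote derivatives in the direction $\xi$. Put $z=(\xi_1+\dot y)/(\kappa_1+y)$. Since $\dot\sigma_k=0$, we have $\dot a/a=-z$. The functions $a^{1/(k-1)}$ and $y$ are concave \cite{ML}. Therefore
\[
-\frac{\ddot\sigma_k}{\sigma_k}=-(\log a)^{\cdot\cdot}+z^2-\frac{\ddot y}{\kappa_1+y}\geq\frac{k}{k-1}z^2 ,
\]
that is,
\begin{equation}\label{eq-conc1}
-\sum_{p\neq q}\sigma_{k-2;pq}\,\xi_p\xi_q\geq\frac k{k-1}\,\frac{a(\xi_1+\dot y)^2}{\kappa_1+y}.
\end{equation}

Let $a_p,b_p,y_p$ be the derivatives with respect to $\kappa_p$, $p>1$. Every monomial of $b$ or of $b_p$ contains a variable of index at least $k$. Every monomial of $a_p$ omits one of $\kappa_2,\dots,\kappa_k$. Hence, with $C=C(n)$,
\[
y\leq C\kappa_k,\qquad b_p\leq C\kappa_ka_p,\qquad \kappa_ka_p\leq Ca .
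\]
It follows that $|y_p|\leq C\kappa_ka_p/a\leq C$. Since $F^p\geq\kappa_1a_p$,
\[
a\,\dot y^2\leq a\Big(\sum_{p>1}|y_p|\Big)\Big(\sum_{p>1}|y_p|\,\xi_p^2\Big)\leq C\epsilon\sum_{p>1}F^p\xi_p^2 .
\]
In \eqref{eq-conc1} we now use $(\xi_1+\dot y)^2\geq(1-\delta)\xi_1^2-\dot y^2/\delta$ and $\kappa_1\leq\kappa_1+y\leq(1+C\epsilon)\kappa_1$. As $\frac k{k-1}>1+\frac1k$, the lemma follows by choosing first $\delta$ and then $\epsilon$ small.
\end{proof}

\begin{proposition}\label{prop-C2}
Let $u$ be strongly convex on $\ol{B_\rho}$, with $G[u]=c$ for a constant $c\leq c_1$. Let $\ell$ be an affine function such that $w=\ell-u$ is negative on $\p B_\rho$ and $w\leq M$ in $B_\rho$. Let $\kappa_1$ be the largest eigenvalue of $(D^2u)^{-1}D^2v$. Then
\[
w^\beta\kappa_1\leq C\quad\text{on }\{w>0\},
\]
where $\beta$ and $C$ depend only on $n$, $k$, $\rho$, $M$ and $c_1$.
\end{proposition}

\begin{proof}
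If $k=1$, then $\kappa_1\leq c$. Let $k\geq2$. We work on the graph of $u^*$, with position vector $X$, second fundamental form $h_{ij}$, and downward unit normal $\nu=\zeta\,(p,-1)$, where $\zeta=1/v(p)$. Let $F^{ij}=\p\sigma_k/\p h_{ij}$ and $\Delta_F=F^{ij}\nabla_i\nabla_j$. Inner products and norms of gradients are taken with respect to $F^{ij}$. Put $\mathcal T=\sum_iF^i\kappa_i^2$.

By the Codazzi equations, $\Delta_F\nu=-\mathcal T\nu$. Hence $\Delta_F\zeta=-\mathcal T\zeta$. Write $\ell(p)=x_0\cdot p+\ell_0$ and $X_0=(x_0,-\ell_0)$. Then $w\zeta=\langle X_0-X,\nu\rangle_{\R^{n+1}}$, and so $\Delta_F(w\zeta)=-kc-\mathcal Tw\zeta$. With $Y=\nabla\log\zeta$, this gives
\begin{equation}\label{eq-w}
\Delta_F\log w=-\frac{kc}{w\zeta}-|\nabla\log w|^2-2\langle\nabla\log w,Y\rangle .
\end{equation}

Set $N=2k+1$ and $\gamma=N\zeta^{-N}$. Then $\gamma\geq N$, and
\begin{equation}\label{eq-zeta}
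\nabla\zeta^{-N}=-\gamma Y,\qquad\Delta_F\zeta^{-N}=\gamma\mathcal T+(N+1)\gamma|Y|^2 .
\end{equation}
Fix $\beta=4k+2N(1+\rho^2)^{N/2}$. The function
\[
\Theta=\log\kappa_1+\beta\log w+\zeta^{-N}
\]
attains its maximum over $\{w>0\}$ at an interior point. Define $\phi$ by $\log\phi=\max\Theta-\beta\log w-\zeta^{-N}$. Then $\phi$ is smooth and $\phi\geq\kappa_1$, with equality at that point. All computations below are made there, in an orthonormal frame that diagonalizes $h_{ij}$. Since $\kappa_1\kappa_k^{k-1}\leq c_1$, we may assume $\kappa_k\leq\epsilon\kappa_1$; otherwise $\kappa_1$ is already bounded at this point.

Let $m$ be the multiplicity of $\kappa_1$. By \cite[Lemma 5]{BCD}, we have $h_{pqi}=\delta_{pq}\phi_i$ for $p,q\leq m$, and
\[
\phi_{ii}\geq h_{11ii}+2\sum_{p>m}\frac{h_{1pi}^2}{\kappa_1-\kappa_p}.
\]
Put $\xi_p=h_{pp1}$, so that $\sum_pF^p\xi_p=0$. Differentiating the equation twice and commuting derivatives,
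\[
\sum_iF^ih_{11ii}=-\sum_{p\neq q}\sigma_{k-2;pq}\,\xi_p\xi_q+\sum_{p\neq q}\sigma_{k-2;pq}\,h_{pq1}^2+kc\kappa_1^2-\mathcal T\kappa_1 .
\]
We keep the terms containing $h_{11p}=\phi_p$ and $h_{1pp}=\xi_p$ for $p>m$. Using $F^p-F^1=(\kappa_1-\kappa_p)\sigma_{k-2;1p}$ and $\kappa_p>0$, we obtain
\begin{equation}\label{eq-phi}
\Delta_F\phi\geq-\sum_{p\neq q}\sigma_{k-2;pq}\,\xi_p\xi_q+\frac2{\kappa_1}\sum_{p>m}F^p\big(\xi_p^2+\phi_p^2\big)-\mathcal T\kappa_1 .
\end{equation}
If $m=1$, then $\xi_1=\phi_1$ and Lemma~\ref{lem-concave} applies. If $m>1$, the Codazzi equations give $\phi_i=0$ for $i\leq m$, and the first term on the right of \eqref{eq-phi} is nonnegative by the concavity of $\sigma_k^{1/k}$. In both cases, with $U=\nabla\log\phi$,
\begin{equation}\label{eq-jacobi}
\Delta_F\log\phi\geq\frac1k|U|^2-\mathcal T .
\end{equation}

By the definition of $\phi$ we have $\beta\nabla\log w=\gamma Y-U$. Combining \eqref{eq-w}, \eqref{eq-zeta} and \eqref{eq-jacobi},
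\[
0\geq\frac1k|U|^2+2\langle U,Y\rangle+2k\gamma|Y|^2-\frac1\beta|\gamma Y-U|^2+(\gamma-1)\mathcal T-\frac{\beta kc}{w\zeta}.
\]
Now $2\langle U,Y\rangle\geq-\frac1{2k}|U|^2-2k|Y|^2$. The choice of $\beta$ gives $\frac1\beta|\gamma Y-U|^2\leq\gamma|Y|^2+\frac1{2k}|U|^2$. Also $2k\gamma\geq2k+\gamma$. So the first four terms have a nonnegative sum, and $\mathcal T\leq\beta kc/(w\zeta)$.

Finally, $\mathcal T\geq F^1\kappa_1^2\geq\frac kn\,c\kappa_1$. Therefore $w\kappa_1\leq n\beta\sqrt{1+\rho^2}$ at the maximum point, and this bounds $\Theta$.
\end{proof}

\section{Existence and uniform estimates}\label{sec-exist}

We solve Dirichlet problems on large balls, and let a normalization at the origin determine the constant. The weight $\eta$ below is needed only in Section~\ref{sec-rigid}.

\begin{proposition}\label{prop-approx}
Let $K$ be a convex body with $0\in\inte K$. Let $R\geq1$, and let $\eta\in C^\infty(\R^n)$ satisfy $1\leq\eta\leq2$. There exist $c>0$ and a strongly convex $u\in C^\infty(\ol{B_R})$ such that
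\[
G[u]=c\eta,\qquad u(0)=0,\qquad h_K\leq u\leq h_K+1\ \text{ on }\p B_R .
\]
Put $f(x)=\max_{|p|\leq R}(x\cdot p-u(p))$ for $x\in\R^n$. Then the following hold.
\begin{enumerate}
\item $-h_K(-p)-1\leq u(p)\leq h_K(p)+|p|/R$ on $B_R$.
\item $f$ is strongly convex in $\inte K$, and $H_k[f]=c\,\eta(Df)$ there.
\item $c\int_{\inte C}\eta(Df)\,dx\leq P_k(C)$ for every convex body $C\subset K$. In particular $c\leq\Lambda_k(K)$.
\item $\det D^2u\geq\big(\binom nk/2\Lambda_k(K)\big)^{n/k}\det D^2v$.
\item If $\rho\leq R/2$, then $Du(B_\rho)\subset K+\frac{4(\rho\,\mathrm{diam}K+1)}{R}\,B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a smooth $\varphi$ with $h_K\leq\varphi\leq h_K+1$ on $\p B_R$. Let $u_c$ solve $G[u_c]=c\eta$ with these boundary values, by Theorem~\ref{thm-dirichlet}. Write $v_R=v-\sqrt{1+R^2}$. For $c<c'$, the comparison principle and \eqref{eq-super} give
\[
u_{c'}+\tbinom nk^{1/k}\big(c^{-1/k}-c'^{-1/k}\big)v_R\leq u_c\leq u_{c'} .
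\]
So $u_c(0)$ is continuous in $c$.

Choose $r>0$ with $rB\subset K$. For $c\geq\binom nkr^{-k}$ we have $u_c\geq r(v_R+R)$, and hence $u_c(0)>0$. For $2c\leq\binom nkT^{-k}$ we have $u_c\leq Tv_R+\max\varphi$, which is negative at the origin when $T$ is large. Thus $u_c(0)=0$ for some $c$. We take $u=u_c$.

The upper bound in (1) is convexity along rays, and the lower bound follows from $u(p)+u(-p)\geq0$. If $x\in\inte K$, then $u(p)-x\cdot p$ is positive on $\p B_R$ and vanishes at $0$. It therefore has an interior minimum, so $x\in Du(B_R)$. This gives (2), by \eqref{eq-legendre}. Statement (3) is Lemma~\ref{lem-flux}. Statement (4) follows from $G[u]\leq2\Lambda_k(K)$ and Maclaurin's inequality. For (5), let $|e|=1$ and $\tau=R/2$. By convexity and (1),
\[
Du(p)\cdot e\leq\frac{u(p+\tau e)-u(p)}\tau\leq h_K(e)+\frac{h_K(p)+h_K(-p)+2}{\tau}. \qedhere
\]
\end{proof}

To obtain strict convexity in the limit, we use the constant rank theorem of Bian and Guan \cite[Theorem 1.1]{BG} in the following form. Let $f$ be a smooth convex solution of $\mathcal F(D^2f,Df)=0$ on a connected open set. Suppose that $\mathcal F$ is smooth, is elliptic at $f$, and satisfies $\mathcal F(0,Df)\neq0$. Suppose also that $A\mapsto\mathcal F(A^{-1},p)$ is convex on positive definite matrices for each $p$. Then $D^2f$ has constant rank. By Lemma~\ref{lem-convex}, this applies to convex solutions of $H_k[f]=c>0$.

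\begin{theorem}\label{thm-exist}
Let $K$ be a convex body. There is a strongly convex Lipschitz function $u$ on $\R^n$ such that $G[u]=\Lambda_k(K)$ and $L=Z(u)$ is a $k$-Cheeger set of $K$. Moreover, statement (1) of Theorem~\ref{thm-main} holds.
\end{theorem}

\begin{proof}
We may assume $0\in\inte K$. Apply Proposition~\ref{prop-approx} with $\eta=1$ and $R_j\to\infty$, and denote the results by $c_j,u_j,f_j$. By (1) and (3), along a subsequence $c_j\to c\leq\Lambda_k(K)$ and $u_j\to u$ locally uniformly, where $u\leq h_K$. Thus $u$ is convex and Lipschitz, and $L=Z(u)\subset K$.

Weak continuity gives $M_k(u)=cM_0(u)$, and (4) gives $M_0(u)\neq0$. By \eqref{eq-mass}, $|L|>0$ and $P_k(L)=c|L|$. Hence $c=\Lambda_k(K)$, and $L$ is a $k$-Cheeger set.

Let $0<c'<\Lambda_k(K)$. Choose $j$ with $c_j>c'$, and put $\tau=(c_j/c')^{1/k}>1$. Then $\tau f_j(x/\tau)$ is a strongly convex solution of $H_k=c'$ on $\inte(\tau K)\supset K$. This proves Theorem~\ref{thm-main}(1).

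It remains to show that $u$ is strongly convex. Fix $x_0\in\inte L$, so that $u(p)-x_0\cdot p\to\infty$ as $|p|\to\infty$. Given $\rho_0$, choose $\ell(p)=x_0\cdot p+\ell_0$ and $\rho>\rho_0$ such that $\ell-u\geq2$ on $B_{\rho_0}$ and $\ell-u\leq-1$ on $\p B_\rho$. For large $j$, Proposition~\ref{prop-C2} applies to $u_j$ and gives
\begin{equation}\label{eq-lower}
D^2u_j\geq C(\rho_0)^{-1}I\quad\text{on }B_{\rho_0}.
\end{equation}

Let $N\subset\inte L$ be compact. Then $u(p)-x\cdot p\to\infty$ uniformly for $x\in N$. So the maximizers $Df_j(x)$, $x\in N$, stay in a fixed ball, and $f_j\to f=u^*$ uniformly on $N$. By \eqref{eq-lower}, $0<D^2f_j\leq C$ on $N$. The curvatures of $f_j$ are therefore bounded and nonnegative, with $\sigma_k$ bounded below. Consequently the concave equation $H_k[f_j]^{1/k}=c_j^{1/k}$ is uniformly elliptic on $N$. The Evans--Krylov theorem and the Schauder estimates show that $f$ is smooth in $\inte L$ and satisfies $H_k[f]=\Lambda_k(K)$.

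By \eqref{eq-lower}, $u$ is strictly convex. Every subgradient $x$ of $u$ therefore satisfies $x\cdot e<h_L(e)$ for all $e\neq0$, and so lies in $\inte L$. Hence $Df$ maps $\inte L$ onto $\R^n$. By Sard's theorem, $D^2f$ is invertible at some point, and by the constant rank theorem it is invertible everywhere. Thus $Df:\inte L\to\R^n$ is a diffeomorphism, and $u=f^*$ is strongly convex with $G[u]=\Lambda_k(K)$.
\end{proof}

Since the diffeomorphism $Df$ is proper, $|Df|\to\infty$ at $\p L$. This proves Theorem~\ref{thm-set}, except for uniqueness.

\section{Uniqueness and convergence}\label{sec-unique}

Fix $K$, and let $u$ and $L$ be given by Theorem~\ref{thm-exist}. Write $\Lambda=\Lambda_k(K)$ and $A=D^2u$, and set
\[
a^{ij}(p)=-\det A\;\frac{\p G_p}{\p A_{ij}}(A).
\]
This matrix is smooth and positive definite. By homogeneity, $a^{ij}u_{ij}=k\Lambda\det A$. For a positive definite matrix $X$, put
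\begin{equation}\label{eq-bregman}
\mathcal D_p(X)=\big(G_p(X)-\Lambda\big)\det A+a^{ij}(X_{ij}-A_{ij}).
\end{equation}
By Lemma~\ref{lem-convex}, $\mathcal D_p$ is convex and nonnegative, and it vanishes only at $X=A$. For a convex function $w$, the symbol $w_{ij}$ denotes the distributional Hessian, which is a matrix valued measure.

\begin{lemma}\label{lem-linear}
Let $w$ be a convex Lipschitz function on $\R^n$ with $Z(w)\subset K$. Then
\begin{equation}\label{eq-linear}
\int_{\R^n}a^{ij}w_{ij}\leq\int_{\R^n}a^{ij}u_{ij}=k\Lambda|L| .
\end{equation}
If in addition $w-u$ is convex, then $w-u$ is constant.
\end{lemma}

\begin{proof}
By mollification and the lower semicontinuity of total mass, it suffices to prove \eqref{eq-linear} for smooth $w$. Let $C=Z(w)$. For $t\geq0$, \eqref{eq-mass} gives
\[
\Psi(t):=\Lambda|L+tC|-P_k(L+tC)=\int_{\R^n}\big(\Lambda-G[u+tw]\big)\det D^2(u+tw)\,dp .
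\]
The densities of $M_0(u+tw)$ and $M_k(u+tw)$ are polynomials in $t$. Their coefficients are mixed discriminants of nonnegative matrices, hence nonnegative. So we may integrate term by term, and we find $\Psi(0)=0$ and $\Psi'(0)=\int a^{ij}w_{ij}$.

On the other hand, $L+tC\subset(1+t)K$, and $\Lambda_k((1+t)K)=(1+t)^{-k}\Lambda$. Therefore
\[
\Psi(t)\leq\Lambda\big(1-(1+t)^{-k}\big)|L+tC| ,
\]
which gives $\Psi'(0)\leq k\Lambda|L|$.

If $w-u$ is convex, \eqref{eq-linear} forces its Hessian to vanish. Then $w-u=b\cdot p+\text{const}$, and $L+b=Z(w)\subset K$. The function $\tilde w=u+\log(1+e^{b\cdot p})$ has $Z(\tilde w)=L+[0,b]\subset K$. Applying \eqref{eq-linear} to $\tilde w$ shows that $b=0$.
\end{proof}

We now compare an arbitrary minimizer with $L$ by means of a transport map, in the spirit of Gromov's proof of the isoperimetric inequality \cite{MS}. Because its Jacobian is prescribed, no part of the minimizer is lost at infinity in the variable $p$.

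\begin{proof}[Proof of uniqueness in Theorem~\ref{thm-set}]
Let $C$ be any $k$-Cheeger set of $K$, and put $\theta=|C|/|L|$. The measure $\theta\det A\,dp$ has total mass $|C|$. By McCann's theorem \cite{McCann95}, there is a convex function $w$ whose gradient pushes this measure forward to Lebesgue measure on $C$. Since $\det A>0$ everywhere, $w$ is finite and Lipschitz, and $Z(w)=C$.

Let $X$ be the density of the absolutely continuous part of $w_{ij}$. By \cite[Theorem 4.4]{McCann97},
\[
\det X=\theta\det A\quad\text{almost everywhere.}
\]
The Hessians of the mollifications of $w$ converge to $X$ almost everywhere. So Fatou's lemma and \eqref{eq-mass} give
\[
\int G_p(X)\det A\,dp=\frac1\theta\int G_p(X)\det X\,dp\leq\frac{P_k(C)}\theta=\Lambda|L|=\int\Lambda\det A\,dp .
\]
The singular part of $w_{ij}$ is nonnegative, so \eqref{eq-linear} gives $\int a^{ij}(X_{ij}-A_{ij})\,dp\leq0$. Adding the two inequalities, we obtain $\int\mathcal D_p(X)\,dp\leq0$. Hence $X=A$ almost everywhere, and $w-u$ is convex. By Lemma~\ref{lem-linear}, $w-u$ is constant, and so $C=L$.
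\end{proof}

The same quantity identifies limits of approximate solutions.

\begin{lemma}\label{lem-converge}
Let $u_j$ be strongly convex on $B_{R_j}$, where $R_j\to\infty$, and suppose that $G[u_j]\leq\Lambda+\epsilon_j$ with $\epsilon_j\to0$. Assume that $u_j\to w$ locally uniformly and that $w\leq h_K$. Then $w-u$ is constant.
\end{lemma}

\begin{proof}
Note that $w$ is convex and Lipschitz, with $Z(w)\subset K$. Let $\phi\in C_c^\infty(\R^n)$ with $0\leq\phi\leq1$. By \eqref{eq-bregman} and \eqref{eq-linear},
\[
\limsup_{j\to\infty}\int\phi\,\mathcal D_p(D^2u_j)\,dp\leq\int\phi\,a^{il}(w_{il}-u_{il})\leq\int(1-\phi)\,a^{il}u_{il}\,dp .
\]
The right side tends to $0$ as $\phi$ increases to $1$. Hence $\mathcal D_p(D^2u_j)\to0$ in $L^1_{loc}$, and along a subsequence $D^2u_j\to A$ almost everywhere. By Fatou's lemma, $w_{ee}\geq u_{ee}$ as measures for every direction $e$. So $w-u$ is convex, and Lemma~\ref{lem-linear} applies.
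\end{proof}

\section{Rigidity of admissible solutions}\label{sec-rigid}

The Legendre transform cannot be applied to a non-convex solution $g$. Instead we touch $g$ from above by convex functions that are close to $f$. These will have curvature strictly less than $\Lambda$, except where their gradient lies in a small ball that we are free to choose. The point of contact must then have its gradient in that ball.

\begin{proof}[Proof of Theorem~\ref{thm-main}(2)]
We keep the notation of Section~\ref{sec-unique}, with $f=u^*$. After translating the graph, we may assume $0\in\inte L$ and $u(0)=0$. Fix $p_0\in\R^n$ and $\delta>0$. Choose $\chi\in C_c^\infty(B_\delta(p_0))$ with $0\leq\chi\leq1$ and $\chi\not\equiv0$.

\smallskip
\emph{Step 1: the barriers.} Let $t\in(0,1)$ and $s\in(\frac12,1)$. Apply Proposition~\ref{prop-approx} to the body $sL$ with $\eta=1+t\chi$, and denote the results by $\tilde c,\tilde u,\tilde f$. Since $\Lambda_k(sL)\leq2^k\Lambda$, statement (4) gives
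\[
\int\chi\det D^2\tilde u\,dp\geq2m
\]
for large $R$, where $m>0$ is independent of $t$, $s$ and $R$. By (5), the part of $D\tilde u(\supp\chi)$ outside $sL$ has measure $O(1/R)$. Therefore $\int_{\inte(sL)}\chi(D\tilde f)\,dx\geq m$ for large $R$. Statement (3) now yields
\[
\tilde c\,\big(s^n|L|+tm\big)\leq P_k(sL)=s^{n-k}\Lambda|L| .
\]
For each $t$ we may thus choose $s\in(1-t,1)$ so that $\tilde c<\Lambda$ for all large $R$.

\smallskip
\emph{Step 2: the point of contact.} Fix such $t$ and $s$. Let $N=\frac{1+s}2L$, a compact subset of $\inte L$. The boundary values of $\tilde u$ give
\[
\tilde f(x)\geq R\dist(x,sL)-1\qquad\text{for }x\notin sL .
\]
At the point $D\tilde u(0)$ we have $\tilde f=0$, and by (5) this point lies in $N$ for large $R$. So for large $R$ the maximum of $g-\tilde f$ over $N$ is attained at an interior point $\tilde x$. We may also assume $R>\max_N|Dg|$.

Since $\tilde u$ is strictly convex, $\tilde f$ is $C^1$, and $D\tilde f(x)$ is the maximizer in the definition of $\tilde f(x)$. At $\tilde x$ we have $\tilde p:=D\tilde f(\tilde x)=Dg(\tilde x)\in B_R$. Hence $\tilde x=D\tilde u(\tilde p)$, the function $\tilde f$ is smooth near $\tilde x$, and $D^2\tilde f\geq D^2g$ at $\tilde x$. It follows that
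\[
\tilde c\,\big(1+t\chi(\tilde p)\big)=H_k[\tilde f](\tilde x)\geq H_k[g](\tilde x)\geq\Lambda>\tilde c .
\]
Therefore $\tilde p\in\supp\chi$.

\smallskip
\emph{Step 3: passage to the limit.} Take $t_j\to0$, and choose $s_j\to1$ and $R_j\to\infty$ as above. Denote the resulting objects by $u_j,f_j,N_j,x_j,p_j$. Then $G[u_j]\leq(1+t_j)\Lambda$. By Proposition~\ref{prop-approx}(1), a subsequence of $u_j$ converges locally uniformly to a function $w\leq h_L$ with $w(0)=0$. Lemma~\ref{lem-converge} shows that $w=u$.

Since the $u_j$ are convex and $u$ is differentiable, $Du_j\to Du$ locally uniformly. Passing to a further subsequence, $p_j\to p_\infty\in\supp\chi$. Then $x_j\to x_\infty=Du(p_\infty)\in\inte L$, and
\[
f_j(x_j)=x_j\cdot p_j-u_j(p_j)\to f(x_\infty).
\]
Any $y\in\inte L$ lies in $N_j$ for large $j$. Also $f_j(y)\to f(y)$, because $u(p)-y\cdot p\to\infty$ as $|p|\to\infty$. Consequently
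\[
g(y)-f(y)\leq g(x_\infty)-f(x_\infty)\qquad\text{for all }y\in\inte L .
\]

Thus $g-f$ attains its supremum over $\inte L$ at a point of $Du(B_\delta(p_0))$. Here $p_0$ and $\delta$ are arbitrary, and $Du$ is a diffeomorphism onto $\inte L$. So the supremum is attained on a dense set, and $g-f$ is constant.
\end{proof}

We can now complete the proof of Theorem~\ref{thm-main}. Let $g$ be an admissible solution of \eqref{eq-main} in $\Omega$ with $c\geq\Lambda$. By statement (2), $g-f$ is constant on $\inte L$, and so $c=\Lambda$. If $L\neq K$, then $\p L$ contains a point of $\Omega$. At such a point $|Dg|$ would be infinite, which is impossible. Hence $L=K$. Conversely, if $L=K$, then $f$ solves \eqref{eq-main} with $c=\Lambda$.

\begin{proof}[Proof of Corollary~\ref{cor-cap}]
By Theorem~\ref{thm-main}, it suffices to show that $c\geq\Lambda$. Suppose that $c<c'<\Lambda$. Let $g'\in C^\infty(\ol\Omega)$ be a strongly convex solution of $H_k[g']=c'$. Near $\p\Omega$, the function $g-g'$ increases along the rays from $x_0$. It therefore attains its infimum at an interior point. At that point $c=H_k[g]\geq H_k[g']=c'$, a contradiction.
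\end{proof}

\section{The Brunn--Minkowski inequality}\label{sec-BM}

\begin{proof}[Proof of Theorem~\ref{thm-BM}]
Let $r_i=\Lambda_k(K_i)^{-1/k}$, and let $u_i$ be given by Theorem~\ref{thm-exist} for $K_i$. By Theorem~\ref{thm-set}, $Z(u_i)=L_i$. Inequality \eqref{eq-super} gives
\begin{equation}\label{eq-sum}
G[u_0+u_1]\leq(r_0+r_1)^{-k}\quad\text{on }\R^n .
\end{equation}
We integrate against $M_0(u_0+u_1)$ and use \eqref{eq-mass}. Since $L_0+L_1\subset K_0+K_1$,
\begin{equation}\label{eq-chain}
\Lambda_k(K_0+K_1)\leq\frac{P_k(L_0+L_1)}{|L_0+L_1|}\leq(r_0+r_1)^{-k}.
\end{equation}
This is the required inequality.

Suppose that equality holds. Then $L_0+L_1$ is the $k$-Cheeger set of $K_0+K_1$, and \eqref{eq-sum} is an equality at every point. By Lemma~\ref{lem-convex}, $D^2u_0/r_0=D^2u_1/r_1$. So $u_0/r_0-u_1/r_1$ is affine, and $L_0/r_0$ is a translate of $L_1/r_1$.

Conversely, if $L_0$ and $L_1$ are homothetic, the second inequality in \eqref{eq-chain} is an equality by scaling. The first is an equality when $L_0+L_1$ is the $k$-Cheeger set of $K_0+K_1$.
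\end{proof}

In particular, suppose that $K_0$ and $K_1$ are their own $k$-Cheeger sets. Then the second inequality in \eqref{eq-chain} reads
\[
\Big(\frac{|K_0+K_1|}{P_k(K_0+K_1)}\Big)^{1/k}\geq\Big(\frac{|K_0|}{P_k(K_0)}\Big)^{1/k}+\Big(\frac{|K_1|}{P_k(K_1)}\Big)^{1/k},
\]
with equality only for homothetic bodies. For $k=n$ this is the classical Brunn--Minkowski inequality.

\end{document}
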